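\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\dR}{D_{\mathrm{dR}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
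\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title{Invariance of the parity conjecture for abelian varieties\\ and Artin twists that need not be self-dual}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an abelian variety over a number field $K$ and $p$ an odd prime. We extend the invariance of the $p$-parity conjecture in dihedral extensions to arbitrary Galois extensions $L/K$ and to twists that are not self-dual. For unitary representations $\rho_1,\rho_2$ of $\Gal(L/K)$ with the same Brauer character, section 2 proves the congruence
\[
\frac{W(A/K,\rho_1)}{W(A/K,\rho_2)}\equiv
\frac{(-1)^{\langle\rho_1,X_p(A/L)\rangle+b(\rho_1)}}{(-1)^{\langle\rho_2,X_p(A/L)\rangle+b(\rho_2)}}
\]
modulo a prime above $p$. Here $b(\rho)$ is the valuation of a Birch and Swinnerton-Dyer quotient of the twist, and it is even when $\rho$ is orthogonal. There is no hypothesis on the reduction or the polarization of $A$, or on the ramification of $L/K$. As an application, complex root numbers enter a formula for the order modulo squares of the Tate--Shafarevich groups of cyclic twists.
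\end{abstract}

\section{Root numbers of Artin twists and the parity conjecture}

Throughout, $p$ is an odd prime and $\mathbb C$ is identified with $\Qb$. Let $\mathfrak m$ be the maximal ideal of $\overline{\Z}_p$ and put $\cU=\Qb^\times/(1+\mathfrak m)$. We write $x\sim y$ for equality in $\cU$. Roots of unity of $p$-power order are trivial in $\cU$, and $\cU$ has no $p$-torsion.

Let $K$ be a number field, $A/K$ a polarized abelian variety of dimension $g$, and $L/K$ a finite Galois extension with group $G$.

\begin{definition}[Selmer rank and root number]
Let $X_p(A/L)$ be the Pontryagin dual of the $p^\infty$-Selmer group of $A/L$, tensored with $\Q_p$. For a representation $\rho$ of $G$ put $r(\rho)=\langle\rho,X_p(A/L)\rangle$. The root number is $W(A/K,\rho)=\prod_vW(A/K_v,\rho)$. At a finite place the factor is the $\varepsilon$-factor of the Weil--Deligne representation of $V_pA\otimes\rho$, for a self-dual Haar measure. At $v\mid p$ this representation is given by Fontaine's $D_{\mathrm{pst}}$, and it is compatible with the $l$-adic ones \cite{Noot}. At an infinite place the factor is $(-1)^{g\dim\rho}$.
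\end{definition}

\begin{conjecture}[$p$-parity for orthogonal twists]\label{orth}
If $\rho$ is orthogonal, then $W(A/K,\rho)=(-1)^{r(\rho)}$.
\end{conjecture}

For elliptic curves and $\rho=1$ the situation is as follows.
\begin{itemize}
\item The conjecture holds over totally real fields (see \cite{DD3,Nek1,Nek2,GM}).
\item Over any number field it follows from the finiteness of Tate--Shafarevich groups \cite{DD3}. A proof of this finiteness has recently been announced by OpenAI; see the account in \cite{Geh}. We do not use it.
\end{itemize}

If $\rho$ is not self-dual, $W(A/K,\rho)$ is only a complex number of modulus one. It becomes a sign again after reduction at a prime that ramifies over the real subfield of the coefficient field. We now describe the arithmetic meaning of that sign.

\begin{definition}[Unitary representations]
Let $F/F_0$ be a \emph{ramified} quadratic extension of finite extensions of $\Q_p$, with involution $x\mapsto\bar x$. Let $\cO$, $\F$ and $\ord$ be the ring of integers, residue field and normalized valuation of $F$, and let $\pi$ be a uniformizer with $\bar\pi=-\pi$. Thus
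\begin{equation}\label{sign}
x/\bar x\sim(-1)^{\ord x}\qquad(x\in F^\times).
\end{equation}
A \emph{unitary} representation of $G$ is an $F[G]$-module of finite dimension with a non-degenerate invariant hermitian form $h$.
\end{definition}

A representation over a CM field becomes unitary at every prime above $p$ that ramifies over the real subfield. In particular all representations of $p$-groups are unitary. Orthogonal and symplectic representations over $F_0$ also become unitary over $F$; in the symplectic case one multiplies the form by $\pi$.

Let $\rho$ be unitary, and let $\Lambda\subset\rho$ be a stable lattice on which $h$ is integral, with basis $\mathbf w$. The space $V=V_pA\otimes\rho$ has a skew-hermitian pairing with values in $F(1)$. The lattice $T=T_pA\otimes\Lambda$ is contained in its dual $T^\#$.

\begin{definition}[Volumes above $p$]\label{vol}
Let $w\mid v\mid p$ be places of $L$ and $K$, let $d=[K_v:\Q_p]$, and put $D_v(\rho)=(L_w\otimes_{\Q_p}\rho)^{G_w}$. Extending each embedding $K_v\to\Qb$ to $L_w$ gives an isomorphism
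\[
j:D_v(\rho)\otimes_F\Qb\longrightarrow(\rho\otimes_F\Qb)^d .
\]
For a basis $\mathbf b$ of $D_v(\rho)$, let $\Omega(\mathbf b)$ be the determinant of $j$ in the bases $\mathbf b$ and $\mathbf w$. Put $a_v=1$ if the quadratic character $\det\Ind_{K_v}^{\Q_p}\rho\bmod\pi$ is ramified, and $a_v=0$ otherwise. We call $\mathbf b$ \emph{normalized} if $2\ord\Omega(\mathbf b)=a_v\ord p$. Let $\mathcal D_v$ be the lattice spanned by a normalized basis.
\end{definition}

To see that such bases exist, extend the involution to an element $\iota$ of the inertia group of $F_0$. The form $h$ and the trace of $K_v/\Q_p$ give a hermitian form on $D_v(\rho)$. Writing the trace as a sum over embeddings, we find
\begin{equation}\label{disc}
\disc(\mathbf b)=\pm\,\Omega(\mathbf b)\;\iota\bigl(\Omega(\mathbf b)\det\rho(g_0)\bigr)\,\disc(\mathbf w)^d .
\end{equation}
The sign and $g_0\in G_w$ record how $\iota$ moves the chosen embeddings; they depend on $\rho$ only through its dimension. Both discriminants lie in $F_0$. Hence $\ord\Omega(\mathbf b)$ is an integer, and $\mathbf b$ can be rescaled as required.

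We write $\len$ for length over $\cO$, and $\ind$ for the length of the cokernel of a map minus the length of its kernel. The groups $H^1_f$ are those of \cite{BK}; note that $r(\rho)=\dim_FH^1_f(K,V)$.

\begin{definition}[The exponent $b$]
Let $\Sha(T)$ be the Selmer group of $V/T$ modulo its maximal divisible subgroup. For $v\nmid p$ finite put $\nu_v(T)=\len H^1_f(K_v,T)$. For $v\mid p$, a basis of $\Lie A$ and the Bloch--Kato logarithm identify $H^1_f(K_v,V)$ with $D_v(\rho)^g$. We then put, for $n$ large,
\[
\nu_v(T)=\len(p^{-n}\mathcal D_v^g/\mathcal D_v^g)-\ind\bigl(\log:H^1_f(K_v,T)\to p^{-n}\mathcal D_v^g\bigr).
\]
The Tamagawa exponent $c_v(T)=\nu_v(T)+\ord L_v(V,0)$ vanishes for almost all $v$. Define
\[
b(\rho)=b(T)=\len\Sha(T)+\sum_{v\nmid\infty}c_v(T)+\ind\bigl(H^1_f(K,T)\to H^1_f(K,T^\#)\bigr)\quad\in\Z/2\Z .
\]
\end{definition}

The last term takes the place of the regulator, and vanishes if $T=T^\#$. The basis of $\Lie A$ does not matter because $\ord p$ is even. Lemma \ref{isog} shows that $\Lambda$ does not matter either.

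\begin{conjecture}[$p$-parity for unitary twists]\label{unit}
If $\rho$ is unitary, then $W(A/K,\rho)\equiv(-1)^{r(\rho)+b(\rho)}\pmod{\mathfrak m}$.
\end{conjecture}

The motivation comes from applying \eqref{sign} to the normalized leading term $x$ of $L(A,\rho,s)$. The equivariant Birch and Swinnerton-Dyer formula predicts $\ord x$, and the functional equation predicts $x/\bar x$. Predictions of this kind are studied by Dokchitser, Evans and Wiersema \cite{DEW}.

\begin{remark}\label{selfdual}
Suppose that $\rho$ and $\Lambda$ come from a self-dual representation over $F_0$. If $\mathbf b$ is defined over $F_0$, then $\Omega(\mathbf b)\in F_0^\times\sqrt D$, where $\det\Ind_{K_v}^{\Q_p}\rho$ cuts out $\Q_p(\sqrt D)$. So $\mathbf b$ differs from a normalized basis by a determinant of even valuation. Lengths are doubled on passing from $F_0$ to $F$.

For orthogonal $\rho$ this gives $b(\rho)=0$, so Conjecture \ref{unit} is Conjecture \ref{orth}. For symplectic $\rho$ the factor $\pi$ in the form gives $b(\rho)\equiv r(\rho)$. In that case Conjecture \ref{unit} is the known equality $W(A/K,\rho)=1$ \cite{Sab}.
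\end{remark}

\section{Invariance of the parity conjecture for unitary twists}

\subsection{The main theorem and its consequences}

\begin{theorem}\label{main}
Let $p$ be odd, $A/K$ any abelian variety and $L/K$ any finite Galois extension. Let $\rho_1,\rho_2$ be unitary representations of $G$, for the same $F/F_0$, whose characters agree on the elements of order prime to $p$. Then
\[
\frac{W(A/K,\rho_1)}{W(A/K,\rho_2)}\equiv\frac{(-1)^{r(\rho_1)+b(\rho_1)}}{(-1)^{r(\rho_2)+b(\rho_2)}}\pmod{\mathfrak m}.
\]
\end{theorem}

Equivalently, $\Delta(\rho)=W(A/K,\rho)(-1)^{r(\rho)+b(\rho)}\in\cU$ depends only on the Brauer character of $\rho$. Note that $\Delta$ is multiplicative in direct sums. It is also unchanged when $F_0$ is replaced by an extension of odd ramification index.

\begin{remark}
The closest earlier results concern self-dual twists.
\begin{itemize}
\item Let $G=D_{2p^n}$, let $\rho_1$ be irreducible of degree $2$ and let $\rho_2=1\oplus\det\rho_1$. For elliptic curves and $p\ge5$ the statement is then the main theorem of de La Rochefoucauld \cite{Roc}. It builds on work of T.~and V.~Dokchitser \cite{DD2,DD3}, which also covers $p=3$. For abelian varieties under semistability hypotheses see \cite{DD2,BD}.
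\item Mazur and Rubin \cite{MR} expressed the change of Selmer parity through arithmetic local constants. Nekov\'a\v r compared these with root numbers away from $p$ \cite{Nek1}, and above $p$ in the tame abelian potentially Barsotti--Tate case \cite{Nek2}. Burungale, Kobayashi, Nakamura and Ota did so in rank two over $\Q_p$ \cite{BKNO}.
\end{itemize}
The point of Theorem \ref{main} is that self-duality is no longer required. The global step of the proof is that of \cite{MR}. Away from $p$ we use Deligne's congruence for $\varepsilon_0$-factors, as in \cite{Roc,Nek1}. Above $p$ we prove what we need of the equivariant local $\varepsilon$-conjecture (see \cite{FK,BB,Bre}). The passage to Berger's differential equation used there goes back to Nakamura \cite{Nak} and Ishida--Nakamura \cite{IN}.
\end{remark}

Let $\chi$ be a character of order $p^n>1$ and let $B=A\otimes\Z[\chi]$ be the twisted abelian variety. With $F=\Q_p(\chi)$ we have $T=T_pB$ and $\F=\F_p$. Then $c_v(T)=\ord_pC_v(B)$. Here $C_v(B)$ is the Tamagawa number, multiplied for $v\mid p$ by the volume of the Lie algebra of the N\'eron model relative to $\mathcal D_v^g$. Taking $\rho_1=\chi$ and $\rho_2=1$ gives the following.

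\begin{corollary}
If the polarization of $A$ has degree prime to $p$, then
\[
\frac{W(A/K,\chi)}{W(A/K)}\equiv(-1)^{r(\chi)+r(1)+\ord_p\left(\#\Sha(B/K)[p^\infty]_{/\mathrm{div}}\prod_vC_v(B)\right)}\pmod{\mathfrak m}.
\]
\end{corollary}

The last term cannot be dropped, as Stein's Tate--Shafarevich groups of non-square order show \cite{St}.

\begin{theorem}\label{app1}
Let $P$ be a normal $p$-subgroup of $G$, possibly trivial. If Conjecture \ref{orth} holds for $A$ and the orthogonal representations of $G/P$, then Conjecture \ref{unit} holds for $A$ and all unitary representations of $G$.
\end{theorem}

\begin{proof}
The Brauer character $\beta$ of a unitary $\rho$ is self-dual and comes from $G/P$. The function $x\mapsto\beta(x_{p'})$, where $x_{p'}$ is the $p$-regular part of $x$, is a virtual character of $G/P$ \cite[Theorem 43]{Ser1}. Write it as $\sigma_+-\sigma_-$ with no common constituent. Both $\sigma_\pm$ are self-dual and have characters with values in $\Q_p^{\mathrm{ur}}$, whose Brauer group is trivial. So each is the sum of an orthogonal and a symplectic representation defined over $\Q_p^{\mathrm{ur}}$. After an unramified extension of $F_0$, Remark \ref{selfdual} gives $\Delta(\sigma_\pm)=1$. Theorem \ref{main} gives $\Delta(\rho\oplus\sigma_-)=\Delta(\sigma_+)$.
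\end{proof}

\begin{theorem}\label{app2}
Suppose that $G$ has a normal $p$-subgroup with abelian quotient. If the $p$-parity conjecture holds for $A$ over $K$ and over its quadratic extensions in $L$, then Conjecture \ref{unit} holds for all unitary representations of $G$. For such $G$ it therefore holds unconditionally when $A$ is an elliptic curve and $K$ is totally real.
\end{theorem}

\begin{proof}
An orthogonal representation of an abelian group is a sum of characters of order at most $2$ and of terms $\chi\oplus\chi^{-1}$. For the latter the root number is $1$, and $r$ is even because $X_p(A/L)$ is self-dual \cite{DD1}. Now apply Theorem \ref{app1}. For the last assertion use the known $p$-parity of $A$ and of its quadratic twists.
\end{proof}

We do not prove Conjecture \ref{unit} outright. Theorem \ref{app1} shows that it is equivalent to its special case, Conjecture \ref{orth}. The prime $2$ is not treated.

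\subsection{Reduction to the case of self-dual lattices}

Once the $\mathcal D_v$ are fixed, $b(T)$ is defined for every Galois-stable lattice $T\subset V$ with $T\subset T^\#$.

\begin{lemma}\label{isog}
For two such lattices $T'\subset T$, with the same $\mathcal D_v$,
\[
b(T)-b(T')\equiv\sum_{v\mid\infty}\len H^0(K_v,T/T')\pmod2 .
\]
Consequently $b(\rho)$ does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
This is the isogeny argument of Cassels and Tate \cite[I.7]{Mil}. Let $i$, $i^\#$ and $i_v$ be the indices of
\[
H^1_f(K,T')\to H^1_f(K,T),\quad H^1_f(K,T^\#)\to H^1_f(K,T'^\#),\quad H^1_f(K_v,T')\to H^1_f(K_v,T).
\]
The Selmer group of $T/T'$ is an extension of $\ker(\Sha(T')\to\Sha(T))$ by the cokernel of the first map. The dual Selmer group is described in the same way by the second map. The Greenberg--Wiles formula and Cassels--Tate duality \cite{Fl} therefore give
\[
i-i^\#+\len\Sha(T')-\len\Sha(T)=\sum_{v\nmid\infty}i_v-\sum_{v\mid\infty}\len H^0(K_v,T/T').
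\]
We have $i_v=c_v(T)-c_v(T')$, and the regulator terms of $T'$ and $T$ differ by $i+i^\#$. This proves the congruence. If $\Lambda'\subset\Lambda$ has colength $n$, the archimedean sum is $gn[K:\Q]$. Renormalizing the $\mathcal D_v$ changes $b$ by the same amount.
\end{proof}

The space $V_pA\otimes F$ has a stable self-dual lattice $T_A\supset T_pA$. Indeed, let $T_0\supset T_pA$ be maximal among stable integral $\Z_p$-lattices. Then $pT_0^\#\subset T_0$, and we may take $T_A=\cO T_0+\pi^{(\ord p)/2}\cO T_0^\#$.

\begin{proposition}
In proving Theorem \ref{main} we may assume that $\rho_1,\rho_2$ have self-dual lattices $\Lambda_1,\Lambda_2$ with $G$-isometric reductions, and we may replace $b(\rho_i)$ by $b(T_A\otimes\Lambda_i)$.
\end{proposition}

\begin{proof}
Replace the pair by $(\rho_1\oplus\rho_1,\rho_1\oplus\rho_2)$, so that all composition factors modulo $\pi$ have even multiplicity. Enlarge $\F$ to a splitting field. Let $\rho$ be either representation and $\Lambda$ a maximal stable integral lattice.

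Then $\pi\Lambda^\#\subset\Lambda$. The form $\pi h$ on $\Lambda^\#/\Lambda$ is alternating and has no non-zero isotropic submodule. So $\Lambda^\#/\Lambda$ is an orthogonal sum of simple symplectic modules. Such a module has even multiplicity in $\Lambda/\pi\Lambda^\#$, where $h$ is symmetric and non-degenerate. Hence it has even multiplicity in $\Lambda^\#/\Lambda$. After a quadratic extension of $\F$, the module $\Lambda^\#/\Lambda$ thus has a stable Lagrangian. Its preimage is a self-dual lattice, which we call $\Lambda$ again.

Let $Y\subset\Lambda/\pi$ be a simple isotropic submodule. Lift it to a Witt decomposition $\Lambda=\Lambda_+\oplus\Lambda_0\oplus\Lambda_-$ of hermitian $\cO$-modules. Over $F(\pi^{1/3})$ the lattice $\pi^{-1/3}\Lambda_+\oplus\Lambda_0\oplus\pi^{1/3}\Lambda_-$ is stable and self-dual, with reduction $Y\oplus Y^\perp/Y\oplus Y^\vee$. Repeating this inside $Y^\perp/Y$ makes the reduction semisimple.

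The reductions for $\rho_1$ and $\rho_2$ are now isomorphic, and they become isometric over a finite extension of $\F$. Finally, by Lemma \ref{isog}, replacing $T_pA$ by $T_A$ changes both exponents by the same amount.
\end{proof}

\subsection{The case of self-dual lattices}

We use the following notation:
\begin{itemize}
\item $T_i=T_A\otimes\Lambda_i$, and $\mathcal T$ is their common reduction, a symplectic Galois module;
\item $\mathcal F_{i,v}\subset H^1(K_v,\mathcal T)$ is the image of $H^1_f(K_v,T_i)$, a Lagrangian for the symmetric Tate pairing;
\item $S_i\subset H^1(K,\mathcal T)$ is the Selmer group defined by the $\mathcal F_{i,v}$;
\item $\delta_v=\dim\mathcal F_{1,v}/(\mathcal F_{1,v}\cap\mathcal F_{2,v})$.
\end{itemize}
By \cite[Theorem 1.4]{MR}, whose proof applies over any finite field of odd characteristic, $\dim S_1-\dim S_2\equiv\sum_v\delta_v\pmod2$. The Kummer sequence gives
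\[
\dim S_i=r(\rho_i)+\dim\Sha(T_i)[\pi]+\dim H^0(K,\mathcal T).
\]
The Cassels--Tate pairing on $\Sha(T_i)$ is perfect and skew-hermitian (\cite{Fl}, \cite[Appendix A]{MR}). Multiplied by $\pi^n$, it induces a non-degenerate $(-1)^{n+1}$-symmetric form on an $\F$-space whose dimension is the number of summands $\cO/\pi^n$. That number is thus even for even $n$, and $\dim\Sha(T_i)[\pi]\equiv\len\Sha(T_i)\pmod2$.

The two root numbers have the same archimedean factors. Theorem \ref{main} is therefore reduced to the following congruence at each finite place:
\begin{equation}\label{local}
\frac{W(A/K_v,\rho_1)}{W(A/K_v,\rho_2)}\sim(-1)^{\delta_v+c_v(T_1)+c_v(T_2)}.
\end{equation}

\subsubsection{Local determinants}

From now on $K$ is a finite extension of $\Q_l$ with residue field $k$ of order $q$, and $G=\Gal(L/K)$ is a local Galois group. Uniformizers correspond to the geometric Frobenius $\phi$, as in \cite{Del}.

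Let $I(G)$ be the group of virtual representations with trivial Brauer character. They have degree zero and determinant of $p$-power order. By \cite[1.8]{Del}, $I(G)$ is generated by the elements
\begin{equation}\label{gen}
\Ind_H^G(\theta\xi-\theta),
\end{equation}
where $\theta$ and $\xi$ are characters of a subgroup $H$, of order prime to $p$ and of $p$-power order respectively.

Call a Weil--Deligne representation $U$ \emph{regular} if $L(U,s)$ and $L(U^\vee(1),s)$ are finite at $s=0$. In that case put
\[
\gamma(U)=\varepsilon(U,\psi,dx)\,L(U^\vee(1),0)/L(U,0).
\]
This factor is multiplicative in exact sequences and inductive in degree zero. We use the same notation for Galois representations.

Let $V$ be a representation of $G_K$ over a finite extension $F$ of $\Q_p$, with stable lattice $T$, and suppose that $V$ is regular over $L$. If $l=p$, we always assume that $V$ is de Rham with Hodge--Tate weights in $\{0,1\}$, and that $\Lie V=\dR(V)/\Fil^0$ is free over $K\otimes F$. Then $H^0(L,V)=H^2(L,V)=0$. If $l\ne p$, also $H^1(L,V)=0$. If $l=p$, there is an exact sequence \cite{BK}
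\[
0\to L\otimes_K\Lie V\xrightarrow{\exp}H^1(L,V)\xrightarrow{\exp^*}L\otimes_K\Fil^0\dR(V)\to0 .
\]
Equivariant splittings give an isomorphism $\log:H^1(L,V)\to L\otimes_K\dR(V)$. Over $\Qb$ the target has a $\Qb[G]$-basis. It is obtained from bases of the spaces $\dR(V)\otimes_{K\otimes F,\tau}\Qb$ and from extensions to $L$ of the embeddings $\tau$ of $K$, as in Definition \ref{vol}.

The complex $R\Gamma(L,T)$ is perfect over $\cO[G]$ \cite[1.6.5]{FK}. Since $K_0(\cO[G])$ injects into $K_0(F[G])$, it is represented by a bounded complex $P$ of free modules of finite rank. Choose bases. For any $G$-lattice $\Lambda$ the complex $(P\otimes\Lambda)^G$ represents $R\Gamma(K,T\otimes\Lambda)$. Splitting $P\otimes F$ and applying $\log$ gives an isomorphism
\[
P^{\mathrm{odd}}\otimes F\longrightarrow(P^{\mathrm{even}}\otimes F)\oplus(L\otimes_K\dR(V)),
\]
where the last summand is omitted if $l\ne p$. This is an invertible matrix over $\Qb[G]$. Let $R_T(\rho)$ be its determinant on $(\,\cdot\otimes\rho)^G$. Up to a sign depending only on $\dim\rho$, it is the Reidemeister torsion of $(P\otimes\rho)^G$.

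Other choices change the class of the matrix in $K_1(\Qb[G])$ by a scalar and an element of $K_1(\cO[G])$. The determinant of the latter on $\rho$ is a unit whose residue depends only on the Brauer character. We thus get a well-defined homomorphism
\[
u_T:I(G)\to\cU,\qquad u_T(\rho)=R_T(\rho)\,\gamma(V\otimes\rho).
\]
It is unchanged by enlarging $L$ or $F$. By Shapiro's lemma, $u_T(\Ind_H^G\rho)$ equals $u_T(\rho)$ computed over $L^H$. Also $u_T(\chi\rho)=u_{T\otimes\chi}(\rho)$ for every character $\chi$ of $G$.

\begin{proposition}\label{key}
If $V$ is regular over every finite extension of $K$, then $u_T=1$.
\end{proposition}

This applies to $T_A$, by the weights of Frobenius on $V_pA$.

\subsubsection{Deduction of the local congruence}

Since $V_i=T_i\otimes F$ is conjugate to $V_i^\vee(1)$, formula \eqref{sign} gives $\gamma(V_i)\sim W(A/K,\rho_i)(-1)^{\ord L(V_i,0)}$. Given Proposition \ref{key}, the congruence \eqref{local} thus amounts to
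\begin{equation}\label{tors}
R_{T_A}(\rho_1-\rho_2)\sim(-1)^{\delta+\nu(T_1)+\nu(T_2)}.
\end{equation}

The fibre product $\Lambda$ of $\Lambda_1$ and $\Lambda_2$ over their reduction is free over the local ring $\cO\times_\F\cO$. Take a basis $(\mathbf w_1,\mathbf w_2)$. Replace $(P\otimes\Lambda)^G$ by a minimal complex, with bases $\mathbf c^0,\mathbf c^1,\mathbf c^2$. This multiplies the two torsions by congruent units. We obtain based complexes $C_i=[C_i^0\to C_i^1\to C_i^2]$ representing $R\Gamma(K,T_i)$. They satisfy $C_i^n/\pi=H^n(K,\mathcal T)$, and their bases have the same reductions.

Local duality is a quasi-isomorphism between minimal complexes, hence an isomorphism. It gives perfect sesquilinear pairings $C_i^n\times C_i^{2-n}\to\cO$, with $\langle dx,y\rangle=\pm\langle x,dy\rangle$, which reduce to the Tate pairings for $\mathcal T$. Let $N_i\subset C_i^1$ be the module of cocycles with class in $H^1_f$. It is a saturated Lagrangian with reduction $\mathcal F_i$.

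If $l=p$, choose a symplectic basis $(e_a,f_a)$ of $\dR(V_pA)$, with the $f_a$ spanning $\Fil^0$. Choose a normalized basis $\mathbf b_i$ of $D(\rho_i)$, with hermitian dual basis $\mathbf b_i^*$. Form two families in $C_i^1\otimes F$:
\begin{itemize}
\item $\mathbf m$ consists of $d\mathbf c^0$ and of cocycles representing $\exp(e_a\otimes\mathbf b_i)$;
\item $\mathbf m'$ consists of cocycles sent to $f_a\otimes\mathbf b_i^*$ by $\exp^*$, and of preimages of $\mathbf c^2$.
\end{itemize}
If $l\ne p$, omit all terms involving $\mathbf b_i$. Up to a factor independent of $i$, the torsion of $C_i$ is
\[
\bigl(\Omega(\mathbf b_i)\Omega(\mathbf b_i^*)\bigr)^g\big/\det\nolimits_{\mathbf c^1}(\mathbf m,\mathbf m').
\]
We have $\Omega(\mathbf b_i^*)=\Omega(\mathbf b_i)/\disc(\mathbf b_i)$. The quotient $\Omega(\mathbf b_1)/\Omega(\mathbf b_2)$ is a unit, and $\iota$ is in the inertia group. By \eqref{disc}, the class of the numerator in $\cU$ is independent of $i$.

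Let $\mathbf n$ be a basis of $N_i$, and let $\mathbf n^*$ lift the dual basis of $C_i^1/N_i$. Put $x_i=\det_{\mathbf n}\mathbf m$, so that $\ord x_i=\nu(T_i)$. As $\exp^*$ is adjoint to $\exp$, the matrix $\langle\mathbf m,\mathbf m'\rangle$ is block triangular with determinant $\epsilon_i=\pm\det\langle\mathbf c^0,\mathbf c^2\rangle$. This is a unit whose residue is independent of $i$. Hence
\[
\det\nolimits_{\mathbf c^1}(\mathbf m,\mathbf m')=\bar\epsilon_i\,(x_i/\bar x_i)\det\nolimits_{\mathbf c^1}(\mathbf n,\mathbf n^*).
\]
The residue of the last determinant depends only on $\mathcal F_i$. An isometry exchanging the two vectors in each of $\delta$ hyperbolic pairs carries $\mathcal F_1$ to $\mathcal F_2$, so the two residues differ by $(-1)^\delta$. With \eqref{sign}, this proves \eqref{tors}.

It remains to prove Proposition \ref{key}.

\subsubsection{The case $l\ne p$}

Let $I$ be the inertia group of $K$ and $V_\rho=V\otimes\rho$, with $\rho\in I(G)$. The complex $R\Gamma(I,T\otimes\cO[G])$ is perfect over $\cO[G]$, and $\phi$ is an automorphism of it. Therefore
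\[
\det(-\phi\mid H^1(I,V_\rho))\sim\det(-\phi\mid V_\rho^I).
\]
The complex $R\Gamma(L,T)$ is the fibre of $1-\phi$ on it, and $H^1(I,V_\rho)$ is dual to $V_\rho^\vee(1)^I$. So
\[
R_T(\rho)\sim\frac{\det(1-\phi\mid H^1(I,V_\rho))}{\det(1-\phi\mid V_\rho^I)}
\sim\det(-\phi\mid V_\rho^I)\,\frac{L(V_\rho,0)}{L(V_\rho^\vee(1),0)} .
\]
Thus $u_T(\rho)$ is the class of Deligne's $\varepsilon_0(V_\rho)=\varepsilon(V_\rho)\det(-\phi\mid V_\rho^I)$. By \cite[6.5]{Del}, $\varepsilon_0$ is a unit whose residue depends only on the semisimplified reduction. Hence $u_T(\rho)=1$.

\subsubsection{The case $l=p$: characters}

Let $\omega$ be the Teichm\"uller character. We write $\theta$ also for the lattice $\cO(\theta)$.

\begin{lemma}\label{tate}
Let $\theta$ be a character of $G_K$ of finite order prime to $p$, such that $\theta$ and $\theta\omega$ are non-trivial on $G_L$. Then $u_{\theta(1)}=u_{\theta^{-1}}=1$ on $I(G)$.
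\end{lemma}

\begin{proof}
The complexes for $\theta(1)$ and $\theta^{-1}$ are mutually dual free modules in degree $1$. Since $\exp^*$ is the transpose of $\exp$, we have $R_{\theta^{-1}}(\rho^\vee)\sim R_{\theta(1)}(\rho)^{-1}$. The $\gamma$-factors satisfy the same relation, so it is enough to treat $\theta(1)$.

By \eqref{gen}, we must show that $u_K(\xi):=u_{\theta(1)}(\xi-1)$ is trivial for all $K$, all $\theta\ne1,\omega^{-1}$ and all $\xi$ of $p$-power order. If $\mu$ has order $p$ and cuts out $K_\mu$, then
\begin{equation}\label{line}
u_{K_\mu}(\xi)=\prod_{i\bmod p}u_K(\xi\mu^i)/u_K(\mu^i).
\end{equation}

Suppose that $\xi$ has order $p$. If it is unramified or its ramification break is prime to $p$, the claim is Proposition \ref{cyclic} of the appendix. The break is divisible by $p$ exactly when $K$ contains the $p$-th roots of unity and $\xi$ is the Kummer character of an element of valuation prime to $p$ \cite[III.2]{FV}.

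In that case let $\Pi\simeq\F_p^2$ be generated by $\xi$ and a ramified Kummer character of a unit. Every $\mu\ne1$ in $\Pi$ is ramified, so elements of $K^\times$ have valuation divisible by $p$ in $K_\mu$. Hence $u_{K_\mu}$ is trivial on $\Pi$. By \eqref{line}, the product of $u_K$ over an affine line of $\Pi$ depends only on its direction. The product over the $p+1$ lines through a point $x$ is $u_K(x)^p\prod_{y\in\Pi}u_K(y)$. Therefore $u_K(\xi)^p=u_K(1)^p=1$, and $u_K(\xi)=1$.

Now let $\xi$ have order $p^n$ with $n\ge2$, and take $\mu=\xi^{p^{n-1}}$. By induction and \eqref{line}, $\prod_iu_K(\xi\mu^i)=1$. The $\xi\mu^i$ are conjugate to $\xi$ under the wild inertia group of the coefficient field $\Q_p$, which fixes $\theta$ and acts trivially on $\cU$. The construction of $u_K$ commutes with this action, which changes only $\psi$ and the auxiliary choices. So $u_K(\xi)^p=1$ again.
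\end{proof}

\subsubsection{The case $l=p$: arbitrary reduction}

By \eqref{gen}, it suffices to prove $u_T(\xi-1)=1$ for all $K$ and $T$ as in Proposition \ref{key} and all $\xi$ of $p$-power order. We enlarge $F$ whenever needed.

\medskip\noindent\textbf{Step 1. Placing $\xi$ in a polydisc.}
Let $Z$ be the maximal torsion-free abelian pro-$p$ quotient of $G_K$. We may assume that $\xi$ factors through $Z$. Indeed, let $K_n/K$ be unramified of degree $p^n$. The groups $\mu_{p^\infty}(K_n)$ stabilize, so $\xi\circ N_{K_n/K}$ kills them for large $n$. The special case over $K_n$ then gives $\prod_\lambda u_T(\xi\lambda-\lambda)=1$, where $\lambda$ runs over the characters of $\Gal(K_n/K)$. The special case over $K$ gives $u_{T\otimes\xi}(\lambda-1)=u_T(\lambda-1)=1$. Hence $u_T(\xi-1)^{p^n}=1$, which suffices.

The characters of $Z$ form an open polydisc. Let $\mathbb D$ be a closed subpolydisc centred at $1$ and containing $\xi$, and let $\kappa$ be the universal character on it. Let $\mathcal R$ be the Robba ring of $K$ with coefficients in $F$, and let $\mathsf t\in\mathcal R$ be Fontaine's period. We use the following results.
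\begin{itemize}
\item The cohomology of a $(\varphi,\Gamma)$-module over an affinoid is a perfect complex and commutes with base change. It satisfies Tate duality and the Euler characteristic formula \cite[\S4.4]{KPX}. For families of Galois representations it is Galois cohomology \cite{Pot}.
\item Berger \cite{Ber} attaches to a filtered $(\varphi,N,G_K)$-module a $(\varphi,\Gamma)$-module, by an exact tensor functor sending $D_{\mathrm{pst}}(V)$ to $D_{\mathrm{rig}}(V)$. For a Weil--Deligne representation $U$, let $\mathcal N(U)$ be the module given by the filtration with a single jump, at $0$. Write $\dR(U)$ for its de Rham module. Then $\mathcal N(U)/\mathsf t=\dR(U)\otimes_{K\otimes F}\mathcal R/\mathsf t$. The groups $H^0$ and $H^1$ of this quotient are both $\dR(U)$, the second through cup product with the logarithm of the cyclotomic character, and $H^2=0$.
\item Line bundles are trivial on a closed polydisc and on its product with a closed annulus \cite[Theorem 3.25]{vdP}.
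\end{itemize}
We also use that, as a function with values in $\cU$, a unit on $\mathbb D$ is constant and a unit on an annulus is a monomial.

\medskip\noindent\textbf{Step 2. Removing the Hodge filtration.}
Let $U$ be regular. Then $H^0(\mathcal N(U))=0$, and $H^2(\mathcal N(U))=H^2(\mathsf t\mathcal N(U))=0$ by duality. So reduction modulo $\mathsf t$ gives a surjection $\log:H^1(\mathcal N(U))\to\dR(U)$, which is bijective by a dimension count.

Suppose that $U\xi$ is regular too. Let $e$ be a basis of $\det^{-1}R\Gamma(\mathcal N(U)\otimes\kappa)$ on $\mathbb D$. The chosen embeddings identify $\det\dR(U\xi)$ with $\det\dR(U)$ over $\Qb$. Put
\[
f(U,\xi)=\frac{\log e(\xi)}{\log e(1)}\cdot\frac{\gamma(U\xi)}{\gamma(U)}\in\cU .
\]
This is independent of $e$ and $\mathbb D$. Whenever all terms are regular, $f$ is multiplicative in exact sequences, is invariant under induction, and satisfies
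\begin{equation}\label{cocycle}
f(U,\xi_1\xi_2)=f(U,\xi_1)\,f(U\xi_1,\xi_2).
\end{equation}
These properties follow from additivity of determinants, Shapiro's lemma and translation in $\mathbb D$. Here and below, signs and normalizing constants depend only on dimensions and on the base field, so they cancel between $\xi$ and $1$.

The same construction with $D_{\mathrm{rig}}(V)$ in place of $\mathcal N(U)$ gives $u_T(\xi-1)$. To see this, take $e$ from a based free complex representing $R\Gamma(K,T\otimes\cO[[Z]])$.

Let $U$ be the Weil--Deligne representation of $V$. Since the weights lie in $\{0,1\}$, there is an exact sequence
\[
0\to D_{\mathrm{rig}}(V)\to\mathcal N(U)\to\Lie V\otimes_{K\otimes F}\mathcal R/\mathsf t\to0 .
\]
By the description of $\exp$ and $\exp^*$ in \cite[\S2]{Nak}, its cohomology sequence is
\[
0\to\Lie V\xrightarrow{\pm\exp}H^1(K,V)\xrightarrow{\pm\exp^*}\dR(V)\to\Lie V\to0,
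\]
and likewise for $V\xi$. The quotient module is isomorphic to $(\mathcal R/\mathsf t)^m$, where $m$ is the rank of $\Lie V$. Taking determinants on $\mathbb D$ gives
\begin{equation}\label{hodge}
u_T(\xi-1)=f(U,\xi)\,C(\xi)^{-m}.
\end{equation}
Here $C(\xi)\in\cU$ is the ratio of the values at $\xi$ and at $1$ of a basis of $\det^{-1}R\Gamma(\mathcal R/\mathsf t\otimes\kappa)$, each fibre being trivialized by $H^0\simeq H^1$. It is independent of $V$. Formula \eqref{hodge} requires only that $V$ be regular over the field cut out by $\xi$.

\medskip\noindent\textbf{Step 3. Varying Frobenius.}
For any $U$, let $U_x$ be its twist by the unramified character $\phi\mapsto x$, with $x$ in a closed annulus $\mathbb A$. The $\mathcal N(U_x)\otimes\kappa$ form a family on $\mathbb A\times\mathbb D$, and we can choose $e$ on this whole product.

For $\chi=1,\xi$, reduction modulo $\mathsf t$ gives a map $R\Gamma(\mathcal N(U_x\chi))\to\dR(U_x\chi)[-1]$ of perfect complexes on $\mathbb A$. It is a quasi-isomorphism wherever $U_x\chi$ is regular. The $\gamma$-factors are rational in $x$. Hence $x\mapsto f(U_x,\xi)$ is represented by a meromorphic function on $\mathbb A$. Its zeros and poles lie among the finitely many points where $U_x$ or $U_x\xi$ is not regular.

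\medskip\noindent\textbf{Step 4. Rank one.}
Let $U$ be a character of finite order, and take $\mathbb A=\{1\le|x|\le|q|^{-1}\}$. Suppose first that $\xi$ is ramified. At most one of $U$ and $U\xi$ is unramified. So the non-regular points lie in a set $\{x_0,x_0/q\}$ with $x_0$ a root of unity, and
\[
f(U_x,\xi)\sim a\,x^n(x-x_0)^{n_1}(x-x_0/q)^{n_2}
\]
for a constant $a$ and integers $n,n_1,n_2$.

Let $y$ be a root of unity of order prime to $p$. For all but finitely many $y$, Lemma \ref{tate} applies to the unramified characters $\phi\mapsto y^{\pm1}$ and the element $U\xi-U$. With \eqref{hodge} it gives
\[
f(U_y,\xi)=1,\qquad f(U_{y/q},\xi)=C(\xi).
\]
The first equality forces $n=n_1=0$, and the second then forces $n_2=0$. Hence $f(U_x,\xi)=1$ at all regular points of $\mathbb A$, and $C(\xi)=1$.

If $\xi$ is unramified, write it as a product $\xi_1\xi_2$ of finite-order characters of $Z$ with $\xi_1$, $\xi_2$ and $U\xi_1$ ramified. Then \eqref{cocycle} gives $f(U_x,\xi)=1$, and $C(\xi)=1$ follows as before.

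\medskip\noindent\textbf{Step 5. Conclusion.}
Let $U$ come from $V$. By weak admissibility its Frobenius eigenvalues lie in $\mathbb A$. So each irreducible subquotient is an Artin representation twisted by a point of $\mathbb A$. By Brauer's theorem, $U$ is an integral combination of representations induced from characters of the kind treated in Step 4.

After twisting by any unit $x$ outside a finite set, all these terms and their twists by $\xi$ are regular. Hence $f(U_x,\xi)=1$ for such $x$. The function of Step 3 is finite and non-zero at $x=1$, so $f(U,\xi)=1$ by continuity. Now \eqref{hodge} gives $u_T(\xi-1)=1$. This proves Proposition \ref{key}, and with it Theorem \ref{main}.\qed

\section{Appendix}

This appendix contains the computation in degree $p$ used in Lemma \ref{tate}. The field $K$ is finite over $\Q_p$, and $q=p^f$.

\begin{proposition}\label{cyclic}
Let $\theta\ne1,\omega^{-1}$ have finite order prime to $p$, and let $\xi$ have order $p$. Suppose that the extension $L/K$ cut out by $\xi$ is unramified or has break $t$ prime to $p$. Then $u_{\theta(1)}(\xi-1)=1$.
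\end{proposition}

\begin{proof}
Take $\cO$ unramified over $\Z_p$, with $\F$ large. Let $\theta$ cut out $K'$ and put $L'=LK'$. For a $\Gal(K'/K)$-module $X$, let $X^\theta$ denote the invariants of $X\otimes_{\Z_p}\cO(\theta)$. Fix a generator $\sigma$ of $G$, and put $s=\sigma-1$, $N=\sum\sigma^i$ and $\zeta=\xi(\sigma)^{-1}$. By Kummer theory and the hypothesis on $\theta$, the complex $R\Gamma(L,\theta(1))$ is the free $\cO[G]$-module $P=(1+\mathfrak m_{L'})^\theta$ in degree $1$. The map $\log$ is the usual logarithm.

\medskip\noindent\textbf{Step 1. Reduction to a finite module.}
Let $v$ be the valuation of $L'$ with $v(L^\times)=\Z$. Its values lie in $\Z_{(p)}$. If $L/K$ is unramified, let $y$ be a large power of $p$ times a normal integral basis generator. Otherwise take $y\in L$ with $v(y)$ large and $v(y)\equiv t\pmod p$, so that $v(s^ny)=v(y)+nt$ for $n<p$. Under every embedding of $L$,
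\[
\sum_i\zeta^{-i}\sigma^iy\sim\sum_i\sigma^iy .
\]
This is clear in the unramified case. In the ramified case, use $\sum(\zeta^{-1}\sigma)^i\equiv(\zeta^{-1}\sigma-1)^{p-1}\pmod p$ and $t<v(p)/(p-1)$; both sides are $\sim s^{p-1}y$.

Let $\alpha(\sigma)\in\cO[G]$ generate the Fitting ideal of $M=P/\exp\bigl((\cO_{K'}[G]y)^\theta\bigr)$. It follows that $R_{\theta(1)}(\xi-1)\sim\alpha(1)/\alpha(\zeta)$. So we must prove
\begin{equation}\label{goal}
\frac{\alpha(\zeta)}{\alpha(1)}\,\gamma(\theta(1))\sim\gamma(\theta\xi(1)).
\end{equation}
If $L/K$ is unramified, $M$ is filtered by free $\F[G]$-modules, so we may take $\alpha$ to be a power of $p$. The $\varepsilon$-factors differ by a power of $\zeta$, and the Euler factors agree in $\cU$ because $\theta\ne1$. This settles that case. Assume now that $L/K$ is ramified.

\medskip\noindent\textbf{Step 2. A presentation of $M$.}
Let $\mathcal G=\bigoplus\mathcal G_i$ be the graded ring of the valued field $L'$, and put $Q_i=\mathcal G_i^\theta$. Let $z$ be a uniformizer of $L$ and $a=\sigma z/z-1$. In $\mathcal G$ we have $a=z^t/\beta$ with $\beta\in k^\times$. On the graded pieces of the unit filtration, $s$ sends $x\in\mathcal G_i$ to $iax$. By \cite[V, \S3]{Ser2}, $N$ sends it to
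\[
x^p\quad(i<t),\qquad x^p-a^{p-1}x\quad(i=t),\qquad-a^{p-1}x\quad(i>t,\ i\equiv t\bmod p).
\]
Let $\Fr$ be the $\F$-linear map induced by $x\mapsto x^p$. If $\theta$ is ramified, then $Q_0=0$. Otherwise $\Fr$ has characteristic polynomial $X^f-\theta(\phi)$ on $Q_0$, so $1-\Fr$ is invertible there.

Define $m(j)\in\{0,\dots,p-1\}$ by $j+m(j)t\equiv0\pmod p$. Let $J$ be the set of values $j$ of $v$ with $0<j\le t$, or with $t<j<v(y)$ and $j\equiv t\pmod p$. The chains $j,j+t,\dots,j+m(j)t$, for $j\in J$, partition the degrees of the graded module of $M$. Lift bases of the $Q_j$, $j\in J$, to elements $e\in P$. The $s^ne$ with $0\le n\le m(j)$ then lift a basis of this graded module.

There is a unique isomorphism $C:Q_j\to Q_{j'}$, with $j'\in J$, such that $s^{m(j)}=NC$ on graded pieces:
\begin{itemize}
\item for $j>t$, we have $j'=j$ and $C=1$;
\item for $j=t$, we have $j'=t$ and $C=(1-\Fr)^{-1}$, after identifying $Q_t=aQ_0$ with $Q_0$;
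\item for $j<t$ and $m=m(j)$, we have $j'=(j+mt)/p$ and $\Fr\circ\,C=(-t)^mm!\,a^m$.
\end{itemize}
For each $e$, express $s^{m(j)}e-NCe$ in $M$ as an $\cO$-combination of those $s^ne''$ whose degree $j''+nt$ exceeds $j+m(j)t$. These relations form a square matrix $B(\sigma)$.

At $\sigma=\zeta$ we have $N=0$. Summing the inequalities $nt>m(j)t+j-j''$ along a permutation shows that the product of the terms $s^{m(j)}$ dominates the determinant. At $\sigma=1$ we have $s=0$, and each row is $-pCe$ plus generators of degree greater than $j'$. Thus
\[
\det B(\zeta)\sim(\zeta-1)^{\sum_em(j)},\qquad\det B(1)\sim\det(-pC).
\]
The cokernel of $B$ therefore has length $\sum_e(m(j)+1)=\len M$. So it equals $M$, and we may take $\alpha=\det B$.

Put $Q=\bigoplus_{0\le j<t}Q_j=(\mathcal G/(a-1))^\theta$, which has dimension $ft$, and put $h_t(j)=((1-\zeta)/t)^{m(j)}/m(j)!$. Since $(\zeta-1)^{p-1}\sim-p$, we obtain
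\begin{equation}\label{alpha}
\frac{\alpha(\zeta)}{\alpha(1)}\sim\det\bigl(p(1-\Fr^{-1})\mid Q_0\bigr)\,\frac{\det(\Fr\mid Q)}{(-p)^{ft}}\prod_{0\le j<t}h_t(j)^{\dim Q_j}.
\end{equation}

\medskip\noindent\textbf{Step 3. The determinant of Frobenius.}
The algebra $\mathcal G/(a-1)$ is Galois with group $\Gal(K'/K)$ over the \'etale algebra $\mathcal B=k[z]/(z^t-\beta)$. Hence $\det(\Fr\mid Q)$ is the product of $\det(\Fr\mid\mathcal B)$ and of the values of $\theta$ on the geometric Frobenius elements at the points of $\mathcal B$. The first factor is the Legendre symbol of the discriminant of $\mathcal B/\F_p$.

The product of the values of $\theta$ is $\theta(-N_{L/K}a)$, that is, the value of $\theta|_{G_L}$ at $-a$. It is enough to check this for unramified characters of $G_L$, where it is clear, and for the Kummer character of $z^{1/(q-1)}$. The latter is trivial on $-z$ and is the identity on $k^\times$, so both sides equal $(-1)^{t-1}\beta^{-1}$. Writing $\eta$ for the quadratic character of $k^\times$, we get
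\begin{equation}\label{frob}
\det(\Fr\mid Q)=(-1)^{(f-1)t}\,\eta\bigl((-1)^{(t-1)(t-2)/2}t^t\beta^{t-1}\bigr)\,\theta(-N_{L/K}a).
\end{equation}

\medskip\noindent\textbf{Step 4. The factorials.}
Put $H_t(c)=\prod_{n=0}^{t-1}h_t(c+n)$. The quotient $H_t(c+1)/H_t(c)$ is $\sim c/(\zeta-1)$ if $p\nmid c$, and $\sim p$ otherwise. It does not depend on $t$, so $H_t(c)\sim H_t(0)h_1(c)$. Multiplying over $c$ modulo $p$ gives $H_t(0)^p\sim(\frac tp)^t\bigl(\prod_ch_1(c)\bigr)^{t-1}$. As $p$-th roots are unique in $\cU$, it follows that $H_t(0)\sim(\frac tp)^tH_2(0)^{t-1}$.

We use Stickelberger's congruence. Let $\tau:k\to\F$ be an embedding, identified with its Teichm\"uller lift, and let $0\le n<q-1$ have digits $n_i$ in base $p$. For a primitive $p$-th root of unity $\zeta'$,
\[
-\sum_{u\in k^\times}\tau(u)^{-n}\zeta'^{\,\Tr u}\sim\prod_i\frac{(\zeta'-1)^{n_i}}{n_i!}.
\]
With $n=(q-1)/2$ and $\zeta'=\zeta^{-1/2}$ it gives $H_2(0)^f\sim-\mathfrak g$, where $\mathfrak g=\sum_{x\in k}\zeta^{-\Tr x^2/2}$.

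For each $\tau$, write $\theta\circ N_{L/K}=\tau^{-n_\tau}$ on $k^\times$ with $0\le n_\tau<q-1$, and put $c_\tau=n_\tau/(q-1)$. The $\tau$-component of $Q_j$ is a line if $j\in c_\tau+\Z$, and is zero otherwise. The $n_\tau$ are obtained from each other by cyclic permutation of digits. So the product in \eqref{alpha} is
\begin{equation}\label{fact}
\prod_\tau H_t(c_\tau)\sim\eta(t)^t(-\mathfrak g)^{t-1}\,\mathfrak s,\qquad\mathfrak s=-\sum_{u\in k^\times}\theta(u)\zeta^{-\Tr u}.
\end{equation}

\medskip\noindent\textbf{Step 5. The $\gamma$-factors.}
Choose $\psi$ trivial on $\mathfrak m_K$ and equal to $\zeta^{\Tr u}$ on $k$, and give $\mathfrak m_K$ volume $1$. Then $\gamma(\theta(1))$ is $\sum_u\theta(u)^{-1}\zeta^{\Tr u}$ if $\theta$ is ramified, and $(q-\theta(\phi))/(\theta(\phi)-1)$ otherwise. In both cases
\[
\det\bigl(p(1-\Fr^{-1})\mid Q_0\bigr)\,\mathfrak s\,\gamma(\theta(1))\sim-q .
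\]
Combine this with \eqref{alpha}, \eqref{frob}, \eqref{fact} and $\mathfrak g^2=\eta(-1)q$. The left side of \eqref{goal} becomes
\begin{equation}\label{answer}
\theta(-N_{L/K}a)\cdot\begin{cases}q^{(1-t)/2}&\text{if $t$ is odd,}\\ q^{-t/2}\,\eta(\beta)\,\mathfrak g&\text{if $t$ is even.}\end{cases}
\end{equation}

For the right side, choose $c\in K$ of valuation $-t$ such that $\xi(1+x)=\psi(c(x-x^2/2))$ for $v_K(x)\ge t/2$. In our normalization the reciprocity map sends $1+uN_{L/K}a$ to $\sigma^{\Tr u}$ \cite[XV, \S3]{Ser2}. Hence $c\,N_{L/K}a\equiv-1\pmod{\mathfrak m_K}$. Now
\[
\gamma(\theta\xi(1))=(\theta\xi)(c)^{-1}\int_{\cO_K^\times}(\theta\xi)(u)^{-1}\psi(cu)\,du .
\]
Averaging over units $1+x$ with $v_K(x)>t/2$ shows that only the $u$ with $v_K(u-1)\ge t/2$ contribute. Therefore
\[
\gamma(\theta\xi(1))\sim\theta(c)^{-1}\int_{v_K(x)\ge t/2}\psi(cx^2/2)\,dx .
\]
Since $c\,(N_{L/K}z)^t\equiv-\beta^p$, this is \eqref{answer}.
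\end{proof}

\end{document}
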